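\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\nx}{\mathbb N^{\times}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}

\title[Measure rigidity for very thin semigroups]{Measure rigidity for very thin semigroups\\ and traces on right Toeplitz algebras}
\author{Claude}
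\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study semigroups generated by pairwise coprime integers $a_1<a_2<\cdots$ with $\log\log\log a_n\leq n^{o(1)}$. We show that Lebesgue measure is the only nonatomic probability measure on the circle which is invariant under such a semigroup. There is no hypothesis on entropy. The semigroup may have only $\exp((\log\log T)^{1+o(1)})$ elements up to $T$, whereas the theorem of Einsiedler and Fish requires a power of $T$. We deduce a classification of the traces and KMS$_0$ states on the right Toeplitz algebra of the corresponding affine semigroup.
\end{abstract}
\maketitle

\section{Introduction}

We consider a multiplicative semigroup $\Sigma$ of positive integers and the Toeplitz algebra $\TT(\Sigma\ltimes\N)$. For $\Sigma=\nx$ this is the right Toeplitz algebra of an Huef, Laca and Raeburn \cite{aHLR}. They found its KMS$_\beta$ states for $\beta>1$, and showed by example that uniqueness fails at the critical value $\beta=1$. Laca and Schulz \cite{LS} then completed the classification: for $\beta\leq 1$ every extremal KMS$_\beta$ state comes from Lebesgue measure or from roots of unity.

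When $\Sigma$ is thin, its Dirichlet series converges for every $\beta>0$ and the critical value drops to $0$. The critical equilibrium states are then traces, and correspond to the probability measures on $\T=\R/\Z$ which are invariant under $\theta\mapsto a\theta$ for all $a\in\Sigma$. For the semigroup generated by $2$ and $3$, the expected classification is Furstenberg's conjecture, which grew out of \cite{F}: a nonatomic invariant probability measure should be Lebesgue measure. The same obstacle arises elsewhere in the study of traces and KMS states \cite{BS,LW}.

Rudolph \cite{Ru} and Johnson \cite{J} proved the conjecture for ergodic measures of positive entropy. Einsiedler and Fish \cite{EF} removed the entropy hypothesis for semigroups which have at least $T^\alpha$ elements up to $T$, for some $\alpha>0$ and all large $T$. Such a semigroup needs at least $c\log T/\log\log T$ generators up to $T$. The later variant described in \cite[\S1.2]{K} also requires polynomial growth.

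Our goal is to prove rigidity for semigroups which are much closer to being finitely generated. Our main result (Theorem~\ref{main}) says that if $\Sigma$ is generated by pairwise coprime integers $1<a_1<a_2<\cdots$ such that
\begin{equation}\label{growth}
\text{for every $\epsilon>0$,}\qquad \log\log\log a_n\leq n^{\epsilon}\quad\text{for all large $n$,}
\end{equation}
then Lebesgue measure is the only nonatomic invariant probability measure. Thus it is enough that the number of generators up to $T$ grows faster than every power of $\log\log\log T$. Any infinite set of primes with this property will do, and so will the Fermat numbers. We do not settle Furstenberg's conjecture itself, nor the case of an arbitrary infinite set of generators.

The proof is self-contained, and does not use the theorem of Rudolph and Johnson. It runs as follows. If an invariant measure $\mu$ has a nontrivial Fourier coefficient, then a set $G$ of positive measure consists of points whose orbits are biased. A packing argument shows that $G$ contains no additive cubes of large dimension whose edges are suitable rationals (\S\ref{sec-avg} and \S\ref{sec-cubes}). We then use the Chinese remainder theorem and invariance to show that, for $x\in G$, an approximation to $x$ nearly determines much finer approximations in all but a few of the directions $a_v$ (\S\ref{sec-walls}). This forces the mass of small arcs about a typical point of $G$ to decay very slowly, and only rational points can behave in that way (\S\ref{sec-proof}).

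In \S\ref{sec-traces} we return to $\TT(\Sigma\ltimes\N)$, and find all its KMS$_0$ states and all its extremal traces (Theorem~\ref{traces}). In Appendix~\ref{app} we record consequences for tori and for finitely many generators, and compare our methods with earlier work.

\section{Thin semigroups and their invariant measures}

Throughout, $1<a_1<a_2<\cdots$ are pairwise coprime integers satisfying \eqref{growth}, and $\Sigma$ is the submonoid of $\nx$ which they generate. We write $\|\theta\|$ for the distance from $\theta\in\T$ to $0$, $B(\theta,\rho)$ for the closed arc of radius $\rho$ about $\theta$, and $e(\theta)=e^{2\pi i\theta}$. A Borel probability measure on $\T$ is \emph{invariant} if it is preserved by $\theta\mapsto a\theta$ for every $a\in\Sigma$. Here is our main result.

\begin{theorem}\label{main}
Every nonatomic invariant probability measure on $\T$ is Lebesgue measure.
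\end{theorem}

\begin{cor}\label{extreme}
The extremal invariant probability measures are Lebesgue measure and the uniform measures on the finite orbits $\Sigma\theta$, where $\theta$ is rational with denominator coprime to every $a_v$.
\end{cor}

\begin{proof}
The listed measures are ergodic, and hence extremal. If an extremal $\mu$ is not Lebesgue measure, then it has atoms. The atoms of largest mass form a finite set, and by invariance each $a\in\Sigma$ maps this set injectively into itself. So each such atom $\theta$ is periodic under every $a_v$, and is therefore rational with denominator coprime to $a_v$. The uniform measure on $\Sigma\theta$ is invariant and dominated by a multiple of $\mu$, and hence is $\mu$.
\end{proof}

\begin{example}
The Fermat numbers $2^{2^n}+1$ satisfy \eqref{growth}, as does any pairwise coprime sequence with $a_n\leq\exp\exp(n^C)$ for large $n$. For a thinner example, let $a_n$ be the first prime exceeding both $a_{n-1}$ and $\exp\exp\exp((\log n)^2)$. There are at most $r=\exp\sqrt{\log\log\log T}$ generators up to $T$, and so
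\[
|\Sigma\cap[1,T]|\leq(1+\log_2T)^r=\exp\big((\log\log T)^{1+o(1)}\big).
\]
The semigroup generated by $2$ and $3$ has $\exp((2+o(1))\log\log T)$ elements up to $T$.
\end{example}

We use \eqref{growth} only through the following consequence: for each $C\geq1$,
\begin{equation}\label{small}
\log a_{\lceil(\log N)^C\rceil}=2^{o(N)}\quad\text{as $N\to\infty$.}
\end{equation}
Indeed, taking $\epsilon=1/(2C)$ bounds the logarithm of the left-hand side by $\exp(2\sqrt{\log N})$.

\section{Windows and information}

Let $\Gamma=\Sigma\Sigma^{-1}\subset\Q^\times_+$ and $\RR=\Z[\Sigma^{-1}]$. The group $\Gamma$ is free abelian on the $a_v$, and is lattice ordered by divisibility. It acts on the solenoid $X=\operatorname{Hom}(\RR,\T)$ by $(t\cdot x)(\xi)=x(t\xi)$. Since $X$ is the inverse limit of the circles with coordinates $x(1/n)$, $n\in\Sigma$, each invariant measure $\mu$ on $\T$ lifts to a unique $\Gamma$-invariant probability measure $\PP$ on $X$ under which $x(t)$ has law $\mu$ for every $t\in\Gamma$. We fix $\mu$ and $\PP$.

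\begin{definition}
A \emph{window} is a pair $D=(n,y)\in\Gamma\times(0,\infty)$, and its \emph{size} is $|D|=ny$. We put
\[
B_D=\{z\in X:\|z(1/n)\|\leq1/|D|\},
\]
and define the \emph{information} of $x\in X$ in $D$ by
\[
I_x(D)=-\log\PP(x+B_D)=-\log\mu\big(B(x(1/n),1/|D|)\big).
\]
For $t\in\Gamma$ we write $tD=(tn,y)$. We write $(n,y)\leq(n',y')$ if $n'/n\in\Sigma$ and $y\leq y'$.
\end{definition}

The windows form a lattice. For almost every $x$, all the $x(t)$ lie in the support of $\mu$, and then all the $I_x(D)$ are finite. The following properties are immediate.
\begin{itemize}
\item[(W1)] If $D\leq D'$, then $B_{D'}\subset B_D$ and $0\leq I_x(D)\leq I_x(D')$.
\item[(W2)] $I_{t\cdot x}(n,y)=I_x(n/t,ty)$ for $t\in\Gamma$.
\item[(W3)] The law of $x\mapsto I_x(D)$ depends only on $|D|$.
\end{itemize}

Suppose that $D=(n,y)$ and that $M$ is an integer with $|D|\leq M\leq2|D|$. We partition $X$ according to which arc $[i/M,(i+1)/M)$ contains $x(1/n)$, and call this a \emph{partition adapted to $D$}. For a cell $A$, let $\widetilde A$ be the union of $A$ and its two neighbours on each side. For $x\in A$ we have $A\subset x+B_D\subset\widetilde A$, and $\sum_A\PP(\widetilde A)\leq5$. So if $A(x)$ is the cell containing $x$, then
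\begin{equation}\label{cells}
\PP(A(x))\leq e^{-I_x(D)}\leq\PP(\widetilde{A}(x))\quad\text{and}\quad\int\frac{\PP(\widetilde{A}(x))}{\PP(A(x))}\,d\PP(x)\leq5.
\end{equation}

The next lemma is a pointwise version of the submodularity of entropy.

\begin{lemma}\label{submod}
If $|D\wedge D'|>4$ and $\gamma>0$, then
\[
I_x(D\wedge D')+I_x(D\vee D')\leq I_x(D)+I_x(D')+\gamma
\]
for all $x$ outside a set of measure at most $15e^{-\gamma/2}$.
\end{lemma}

\begin{proof}
Write $D=(n,y)$, $D'=(n',y')$, $g=\gcd(n,n')$ and $l=\operatorname{lcm}(n,n')$. We first claim that
\begin{equation}\label{bezout}
z\in(B_D-B_D)\cap(B_{D'}-B_{D'})\Longrightarrow\|z(1/l)\|\leq2/|D\vee D'|.
\end{equation}
There are real numbers with $|\rho|\leq2/y$ and $|\rho'|\leq2/y'$ such that $z(1/n)=\rho/n$ and $z(1/n')=\rho'/n'$ in $\T$. Then $z(1/g)=\rho/g=\rho'/g$ in $\T$, and $|\rho-\rho'|/g\leq4/|D\wedge D'|<1$, so $\rho=\rho'$. The integers $l/n$ and $l/n'$ are coprime, so $1/l\in\Z n^{-1}+\Z n'^{-1}$. Thus $z(1/l)=\rho/l$, which gives \eqref{bezout}.

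Choose partitions adapted to $D\wedge D'$ and $D\vee D'$, and let $A$ denote cells of the first. Write $p_x(\cdot)=e^{-I_x(\cdot)}$. By Fubini's theorem, the integral of $p_x(D)p_x(D')/\big(\PP(\widetilde A(x))p_x(D\vee D')\big)$ is
\[
\sum_A\frac1{\PP(\widetilde A)}\iint_{\widetilde A\times\widetilde A}\Big(\int_{A\cap(x_1+B_D)\cap(x_2+B_{D'})}\frac{d\PP(x)}{p_x(D\vee D')}\Big)\,d\PP(x_1)\,d\PP(x_2).
\]
By \eqref{bezout}, the domain of the inner integral meets at most nine cells of the second partition, and each contributes at most $1$. So the sum is at most $9\sum_A\PP(\widetilde A)\leq45$. Now \eqref{cells} and the Cauchy--Schwarz inequality give
\[
\int\Big(\frac{p_x(D)p_x(D')}{p_x(D\wedge D')p_x(D\vee D')}\Big)^{1/2}d\PP(x)\leq\sqrt{45\cdot5}=15,
\]
and Markov's inequality finishes the proof.
\end{proof}

\section{Averaging over the semigroup}\label{sec-avg}

Put $R_j=\lceil(\log j)^2\rceil$. By \eqref{small} there is $j_0\geq200$ such that $\log a_{R_j}\leq2^j$ for $j\geq j_0$. For such $j$ and $v\leq R_j$, let $K_{v,j}$ be the power of $2$ satisfying $2^{j-1}<K_{v,j}\log a_v\leq2^j$. Let $\kappa_j$ be the uniform probability measure on the integers
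\[
a^\xi:=\prod_{v\leq R_j}a_v^{\xi_v},\qquad0\leq\xi_v<K_{v,j}.
\]
All of them divide $n_j:=\prod_{v\leq R_j}a_v^{K_{v,j}}$, and $n_j\leq\exp(R_j2^j)$. Let $\lambda_j$ be the law of $b/b'$ for independent $b,b'$ with law $\kappa_j$, and put
\[
\mathcal A_j(x)=\int e(x(t))\,d\lambda_j(t).
\]
The following is a case of Rota's theorem \cite{Ro}.

\begin{lemma}\label{rota}
The functions $\mathcal A_j$ converge almost everywhere, and the limit has integral $\int e\,d\mu$.
\end{lemma}

\begin{proof}
Each $\kappa_{j+1}$ is the convolution of $\kappa_j$ with a probability measure. So there are random elements $t_j$ of $\Gamma$, independent of each other and of $x$, such that $b_j=t_{j_0}\cdots t_j$ has law $\kappa_j$. By invariance, $x_j=b_j^{-1}\cdot x$ is independent of the sequence $(t_i)$. The $\sigma$-algebras $\mathcal F_j$ generated by $x_j,t_{j+1},t_{j+2},\dots$ decrease, and since $x(1)=x_j(b_j)$,
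\[
\EE\big(e(x(1))\,|\,\mathcal F_j\big)=\int e(x(b/b_j))\,d\kappa_j(b).
\]
This bounded reverse martingale converges almost surely. Integrating out the $t_i$ gives $\mathcal A_j(x)$, so dominated convergence gives both assertions.
\end{proof}

Next we show that the orbit of a nonzero rational spends little time near $0$. The exponents for which it is near $0$ form well-separated simplices, and simplices of comparable size pack badly in high dimension.

\begin{prop}\label{nonconc}
For every $\epsilon>0$ there exists $\delta\in(0,1/2)$ with the following property. If $j\geq j_0$ and $z\in\T\setminus\{0\}$ has finite order $q$, with $q$ coprime to $n_j$ and $\log q\leq2^j/100$, then
\[
\kappa_j\{b:\|bz\|<\delta\}\leq\epsilon.
\]
\end{prop}

\begin{proof}
Write $z=c/q$. For $\xi\in\Z^{R_j}$, let $w(\xi)\in(-q/2,q/2]$ be the nonzero integer congruent to $a^\xi c$ modulo $q$. Given $R\leq R_j$, factor $w(\xi)=a_1^{e_1}\cdots a_R^{e_R}w'$ so that none of $a_1,\dots,a_R$ divides $w'$. We call $\xi^*=\xi-(e_1,\dots,e_R,0,\dots,0)$ the \emph{vertex} of $\xi$, so that $w(\xi^*)=w'$, and we put $W_R(\xi)=\log(q/(2|w'|))$. Then $W_R(\xi)$ is nondecreasing in $R$, and
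\[
\sum_{v\leq R}e_v\log a_v\leq W_R(\xi)\leq\log q.
\]
We claim that if $W\geq10\sum_{v\leq R}\log a_v$, then
\begin{equation}\label{pack}
\kappa_j\{a^\xi:W\leq W_R(\xi)<1.1W\}\leq(2R+1)(0.63)^R.
\end{equation}

We may suppose that $W\leq\log q$. Fix the coordinates $\xi_v$ with $v>R$, and place $\xi$ at $(\xi_v\log a_v)_{v\leq R}\in\R^R$. The support of $\kappa_j$ then consists of the lattice points in a box with sides $l_v=K_{v,j}\log a_v\geq50W$. Let
\[
\Omega=\Big\{\eta\in\R^R:\sum_v\eta_v^+<1\text{ and }\sum_v\eta_v^-<1\Big\}.
\]
This set is convex and symmetric, and summing over orthants shows that its volume is $\binom{2R}{R}/R!$.

Suppose that $\xi^*,\eta^*$ are vertices of points in the set \eqref{pack} whose positions differ by an element of $W\Omega$. Write $a^{\eta^*-\xi^*}=P/P'$ with $P,P'\in\Sigma$ coprime, so that $P,P'<e^W$. The integers $Pw(\xi^*)$ and $P'w(\eta^*)$ are congruent modulo $q$ and have modulus less than $q/2$, so they are equal. Hence $P\mid w(\eta^*)$ and $P'\mid w(\xi^*)$, which forces $P=P'=1$. Thus the translates of $(W/2)\Omega$ by distinct vertices are disjoint. They lie in a box with sides $l_v+2.1W\leq1.05\,l_v$, and so the number of vertices is at most
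\[
\frac{(2.1)^R\,R!\,\prod_{v\leq R}l_v}{W^R\binom{2R}{R}}.
\]
The lattice cells of the points with a given vertex lie in a simplex of volume $(1.2W)^R/R!$. So the measure in \eqref{pack} is at most $(2.52)^R/\binom{2R}{R}$, and the claim follows from $\binom{2R}{R}\geq4^R/(2R+1)$.

Now let $r_i=\lfloor(\log i)^2/2\rfloor$; since $j\geq200$, we have $r_i\leq R_j$ for $i\leq8j$. By \eqref{small} we can choose $i_0$ such that $10\sum_{v\leq r_i}\log a_v\leq1.1^i$ for $i\geq i_0$ and $\sum_{i\geq i_0}(2r_i+1)(0.63)^{r_i}\leq\epsilon$. Put $\delta=\frac12\exp(-1.1^{i_0})$, and suppose that $\|a^\xi z\|<\delta$. Then $W_R(\xi)\geq1.1^{i_0}$ for every $R$. Since $W_R(\xi)<1.1^{8j}$, there is a largest $i\in[i_0,8j)$ with $W_{r_i}(\xi)\geq1.1^i$, and for this $i$
\[
1.1^i\leq W_{r_i}(\xi)\leq W_{r_{i+1}}(\xi)<1.1^{i+1}.
\]
Summing \eqref{pack} over $i$ gives the result.
\end{proof}

\section{Biased points and additive cubes}\label{sec-cubes}

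From here until the end of \S\ref{sec-proof} we suppose that $\int e\,d\mu\neq0$, and aim to find an atom of $\mu$. By Lemma~\ref{rota} there are $\zeta$ with $|\zeta|=1$, $\epsilon>0$ and $j_1\geq j_0$ such that
\[
G=\{x\in X:\operatorname{Re}\zeta\mathcal A_j(x)\geq5\epsilon\text{ for all }j\geq j_1\}
\]
has positive measure. We take $\delta$ from Proposition~\ref{nonconc}, and fix an integer $k\geq2$ with $(\cos\pi\delta)^{k/2}\leq\epsilon$. We will study the windows
\[
D_j=\big(n_j,\exp(3R_j2^j)\big)\quad\text{and}\quad D_j^-=\big(n_j,\exp(2R_j2^j)\big),
\]
which satisfy $D_j^-\leq D_j\leq D_{j+1}$.

\begin{lemma}\label{nocube}
Let $j$ be large, let $\theta\in\T$, and suppose that each of $z_1,\dots,z_k$ satisfies the hypotheses on $z$ in Proposition~\ref{nonconc}. Then there is no family $\{x_\omega:\omega\in\{0,1\}^k\}$ in $G$ such that
\[
\Big\|x_\omega(1/n_j)-\theta-\sum_i\omega_iz_i\Big\|\leq1/|D_j^-|\quad\text{for all $\omega$.}
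\]
\end{lemma}

\begin{proof}
Suppose that there is one. For $t=b/b'$ in the support of $\lambda_j$, the number $n_jt$ is a positive integer, and $n_jt\leq n_j^2\leq|D_j^-|\exp(-2^j)$. Since $x_\omega(t)=n_jt\,x_\omega(1/n_j)$, we get
\[
\Big|2^{-k}\sum_\omega e(x_\omega(t))\Big|\leq\prod_{i=1}^k\cos\big(\pi\|n_jtz_i\|\big)+2\pi\exp(-2^j).
\]
The element $(n_j/b')z_i$ has the same order as $z_i$, so Proposition~\ref{nonconc} gives $\lambda_j\{t:\|n_jtz_i\|<\delta\}\leq\epsilon$. Thus, outside a set of $\lambda_j$-measure at most $2\epsilon$, at least half of the cosines are at most $\cos\pi\delta$. Integrating gives $5\epsilon\leq3\epsilon+2\pi\exp(-2^j)$, which is false for large $j$.
\end{proof}

To find cubes we use a variant of the counting argument in \cite{E}.

\begin{lemma}\label{cube}
Let $H_1,\dots,H_k$ be subgroups of a finite abelian group $Z$ whose sum is direct, and write $H_{\leq i}=H_1+\dots+H_i$. Let $Y\subset Z$ be nonempty. Suppose that every coset of $H_i$ which meets $Y$ contains at least $d_i$ points of $Y$, that every coset of $H_{\leq i}$ contains at most $c_i$ points of $Y$, and that $d_i^3>c_i^2$. Then there are $\theta\in Z$ and $z_i\in H_i\setminus\{0\}$ such that $\theta+\sum_i\omega_iz_i\in Y$ for all $\omega\in\{0,1\}^k$.
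\end{lemma}

\begin{proof}
We show by induction that if a coset $C$ of $H_{\leq i}$ meets $Y$, then $Y\cap C$ contains a cube with nonzero edges $z_1\in H_1,\dots,z_i\in H_i$. For $i=0$ a cube is a point. For $i\geq1$, the image of $Y\cap C$ in $Z/H_i$ has at most $c_i/d_i$ elements. The set $Y\cap C$ meets at least $d_i$ cosets of $H_{\leq i-1}$, and we choose an $(i-1)$-dimensional cube in each. Since $d_i>(c_i/d_i)^2$, two of these cubes have bottom vertices which agree modulo $H_i$, and top vertices which agree modulo $H_i$. Because the sum is direct, they have the same edges. So one is the translate of the other by a nonzero element of $H_i$, and together they form the required cube.
\end{proof}

We now fix parameters for the scales $N\leq j<2N$. Put
\begin{equation}\label{params}
\ell=\lceil(\log N)^2\rceil,\quad m=\ell^k,\quad s=2m^8,\quad\VV=\{2\ell+1,\dots,2\ell+s\}.
\end{equation}
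Let $h\geq Ns^4$ be arbitrary, and put $\Delta=h/(Nsm)$ and $\tau_j=2^j/m^3$. We always assume that $N$ is large; how large does not depend on $h$ or $j$. In particular,
\[
\Delta\geq s^2,\qquad h/\Delta\leq N^2,\qquad R_{2N}\leq2\ell,\qquad\log a_v\leq2^{N/2}\ \text{ for $v\in\VV$,}
\]
the last by \eqref{small}. Given $j$, let $u_v$ be the least power of $a_v$ with $u_v\geq e^{\tau_j}$, and put $u_F=\prod_{v\in F}u_v$ for $F\subset\VV$. The $u_v$ are coprime to $n_j$, and
\begin{equation}\label{usize}
\tau_j\leq\log u_v\leq\tau_j+2^{N/2}\leq2\tau_j.
\end{equation}

For $F\subset\VV$, the quantity
\[
f_x(F)=I_x(D_j^-)-I_x(u_F^{-1}D_j^-)
\]
is the information lost by shrinking the window in the directions $F$. It is nondecreasing in $F$. The next proposition says that a biased point rarely loses information in many disjoint sets of directions.

\begin{prop}\label{backward}
Let $\mathcal E_j$ be the set of $x\in G$ with $I_x(D_j^-)\leq h$ for which there are disjoint sets $F_1,\dots,F_m\subset\VV$ with $|F_i|\leq3m$ and $f_x(F_i)\geq\Delta/2$. Then $\PP(\mathcal E_j)\leq e^{-s}$.
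\end{prop}

\begin{proof}
Take $x\in\mathcal E_j$. We first find disjoint sets $T_1,\dots,T_k$, each a union of at least one of the $F$s, such that $T_{\leq i}:=T_1\cup\dots\cup T_i$ satisfies
\begin{equation}\label{chain}
f_x(T_{\leq i})\leq\tfrac54f_x(T_i)\quad\text{for $1\leq i\leq k$.}
\end{equation}
Divide the $\ell^k$ sets into $\ell$ groups of $\ell^{k-1}$, and let $C_p$ be the union of the first $p$ groups. We have $f_x(C_1)\geq\Delta/2$, $f_x(C_\ell)\leq h$ and $(5/4)^{\ell-1}>2N^2$. So $f_x(C_{p+1})\leq\frac54f_x(C_p)$ for some $p<\ell$. We take $T_k=C_p$, and repeat the construction inside the $(p+1)$st group to get $T_{k-1},\dots,T_1$.

Put $\gamma=\Delta/100$. Let $\alpha$, $\alpha_i$ and $\alpha_i'$ be the information of $x$ in $D_j^-$, $u_{T_i}^{-1}D_j^-$ and $u_{T_{\leq i}}^{-1}D_j^-$ respectively, rounded down to multiples of $\gamma$. We divide $\mathcal E_j$ into classes according to these numbers and the sets $T_i$. There are at most $(k+1)^s(100N^2+1)^{2k+1}$ classes. Since $\gamma\geq s^2/100$, it suffices to show that each class has measure at most $(10k+6)e^{-\gamma}$.

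Fix a class, and put $q_i=u_{T_i}$ and $Q=q_1\cdots q_k$. Then $\log Q\leq6m^2\tau_j\leq2^j/100$, so there is a multiple $M$ of $Q$ with $|D_j^-|\leq M\leq2|D_j^-|$. Let $Z=M^{-1}\Z/\Z$ and $H_i=q_i^{-1}\Z/\Z$. The sum of the $H_i$ is direct because the $q_i$ are pairwise coprime. Define $\pi:X\to Z$ by rounding $x(1/n_j)$ down. For $q\mid Q$, the coset $\pi(x)+q^{-1}\Z/\Z$ records which of $M/q$ equal arcs contains $x(q/n_j)$. So the inverse images of these cosets form a partition adapted to $q^{-1}D_j^-$.

By \eqref{cells} and Markov's inequality, we can remove from the class a set of measure at most $5(2k+1)e^{-\gamma}$ so that, for every remaining $x$, the $\pi_*\PP$-measures of $\{\pi(x)\}$, $\pi(x)+H_i$ and $\pi(x)+H_{\leq i}$ lie in
\[
[e^{-\alpha-2\gamma},e^{-\alpha}],\qquad[e^{-\alpha_i-2\gamma},e^{-\alpha_i}]\quad\text{and}\quad[e^{-\alpha_i'-2\gamma},e^{-\alpha_i'}].
\]
Suppose that what remains has measure at least $e^{-\gamma}$, and let $Y_0$ be its image under $\pi$. Then $|Y_0|\geq e^{\alpha-\gamma}$, the set $Y_0$ meets at most $e^{\alpha_i+2\gamma}$ cosets of $H_i$, and each coset of $H_{\leq i}$ contains at most $c_i:=e^{\alpha-\alpha_i'+2\gamma}$ points of $Y_0$.

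Put $d_i=e^{\alpha-\alpha_i-4\gamma}$. Whenever a coset of some $H_i$ contains fewer than $d_i$ surviving points, delete those points. This deletes at most $ke^{\alpha-2\gamma}<|Y_0|$ points in all, and so leaves a nonempty set $Y$. By \eqref{chain},
\[
3\log d_i-2\log c_i\geq3\big(f_x(T_i)-5\gamma\big)-2\big(\tfrac54f_x(T_i)+3\gamma\big)=\tfrac12f_x(T_i)-21\gamma,
\]
which is positive because $f_x(T_i)\geq50\gamma$. So Lemma~\ref{cube} gives a cube in $Y\subset\pi(G)$ with edges $z_i\in H_i\setminus\{0\}$. This contradicts Lemma~\ref{nocube}.
\end{proof}

\section{Enlarging a window at little cost}\label{sec-walls}

We keep the notation of \S\ref{sec-cubes}, and put $J_x=\min(I_x,h)$. Fix $j\in[N,2N)$. For each $x$, choose $U(x)\subset\VV$ to minimise
\[
J_x(u_UD_j)-\Delta|U|,
\]
breaking ties by a fixed ordering. We call the elements of $\WW(x)=\VV\setminus U(x)$ the \emph{walls} of $x$. Comparison with $U=\emptyset$ gives
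\begin{equation}\label{cheap}
J_x(u_{U(x)}D_j)\leq J_x(D_j)+s\Delta.
\end{equation}
For $v\in\WW(x)$, comparison with $U(x)\cup\{v\}$ gives
\begin{equation}\label{wall}
I_x(u_{U(x)}D_j)<h\quad\text{and}\quad I_x(u_vu_{U(x)}D_j)-I_x(u_{U(x)}D_j)\geq\Delta.
\end{equation}

\begin{prop}\label{fewwalls}
We have $\PP\{x\in G:|\WW(x)|>4m^2\}\leq N^{-2}$.
\end{prop}

The idea is to look at exponentially many translates of a point. If too many of them have many walls, then one of them lies beyond walls of $m$ others, in disjoint directions. That translate belongs to $\mathcal E_j$.

\begin{proof}[Proof of Proposition~\ref{fewwalls}]
For $4m^2<w\leq s$, put $G_w=\{x\in G\setminus\mathcal E_j:|\WW(x)|=w\}$. We will show that
\begin{equation}\label{Gw}
\PP(G_w)\leq2(m2^{-m}+e^{-s}).
\end{equation}
Since $m\geq(\log N)^4$, summing over $w$ and using Proposition~\ref{backward} gives the result.

Split $\VV$ into $s/2$ pairs. A \emph{transversal} is a set $\omega\subset\VV$ containing one element of each pair. Put $x_\omega=u_\omega^{-1}\cdot x$; each $x_\omega$ has law $\PP$. By (W2), for any two transversals
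\begin{equation}\label{move}
I_{x_{\omega'}}(n,y)=I_{x_\omega}\big(nu_{\omega'}/u_\omega,\ yu_\omega/u_{\omega'}\big).
\end{equation}
Since $|\omega|=|\omega'|$, \eqref{usize} gives $|\log(u_\omega/u_{\omega'})|\leq s2^{N/2}\leq2^j$.

Given disjoint unions of pairs $\VV_1,\dots,\VV_m$, we say that $\omega$ is \emph{marked} for $x$ if $x_\omega\in G_w$ and
\begin{equation}\label{marked}
m\leq|(\WW(x_\omega)\cap\VV_i)\setminus\omega|\leq3m\quad\text{for $1\leq i\leq m$.}
\end{equation}
Choose $\omega$ uniformly, and assign the pairs independently to the $\VV_i$, with probability $4m/w$ for each $i$, leaving the others unassigned. Then $x_\omega$ is independent of $\omega$ and the $\VV_i$. Given $x_\omega\in G_w$, each count in \eqref{marked} is a sum of independent $\{0,1\}$-valued variables, one for each pair, with total mean $2m$. By Chernoff's inequality, \eqref{marked} fails with probability at most $2me^{-m/6}\leq1/2$. We can therefore fix the $\VV_i$ so that a random $\omega$ is marked for a random $x$ with probability at least $\PP(G_w)/2$.

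For transversals $\omega,\omega'$, subsets $U,F$ of $\VV$ and $v\in\VV$, consider the windows
\begin{equation}\label{two}
D=\big(n_ju_Uu_{\omega'}/u_\omega,\ \exp(3R_j2^j)u_\omega/u_{\omega'}\big)\quad\text{and}\quad D'=u_vu_F^{-1}D_j^-.
\end{equation}
We call $x$ \emph{regular} if, whenever $|D\wedge D'|>4$, the inequality in Lemma~\ref{submod} holds at $x_\omega$ with $\gamma=\Delta/2$. The other points have measure at most $15s8^se^{-\Delta/4}\leq e^{-s}$. Fix a regular $x$.

Suppose that $\omega,\omega'$ are marked and agree outside $\VV_i$, and that
\begin{equation}\label{defF}
F:=(\WW(x_{\omega'})\cap\omega)\setminus\omega'
\end{equation}
is nonempty. Then $F\subset\VV_i$ and $|F|\leq3m$. We claim that $f_{x_\omega}(F)\geq\Delta/2$. To see this, take $U=U(x_{\omega'})$ and $v\in F$ in \eqref{two}. The exponent of $u_{v'}$ in $u_Uu_{\omega'}/u_\omega$ is $-1$ for $v'\in F$, and is nonnegative otherwise. The second coordinate of $D$ is at least that of $D_j^-$. Hence
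\[
D\wedge D'=u_F^{-1}D_j^-\quad\text{and}\quad D\vee D'=u_vD,
\]
and $|D\wedge D'|>4$ because $\log u_F\leq6m\tau_j$. By \eqref{wall} and \eqref{move}, $I_{x_\omega}(u_vD)-I_{x_\omega}(D)\geq\Delta$. Regularity now gives $I_{x_\omega}(D')-I_{x_\omega}(u_F^{-1}D_j^-)\geq\Delta/2$, and the claim follows because $D'\leq D_j^-$.

Say that a marked $\omega$ is \emph{stuck in $\VV_i$} if the set \eqref{defF} is empty for every marked $\omega'$ which agrees with $\omega$ outside $\VV_i$. If $\omega$ is marked, then $x_\omega$ has a wall, so $I_{x_\omega}(D_j^-)<h$ by \eqref{wall}. If it were stuck in no $\VV_i$, the claim would put $x_\omega$ in $\mathcal E_j$, contrary to $x_\omega\in G_w$. So every marked transversal is stuck somewhere.

Finally, fix $i$ and consider the transversals with a given restriction outside $\VV_i$. If any is marked, choose a marked one $\omega'$. A transversal in this family which is stuck in $\VV_i$ must avoid $(\WW(x_{\omega'})\cap\VV_i)\setminus\omega'$. By \eqref{marked}, this prescribes it on at least $m$ pairs. So at most a proportion $2^{-m}$ of all transversals are stuck in $\VV_i$, and at most a proportion $m2^{-m}$ are marked. Integrating over $x$ gives \eqref{Gw}.
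\end{proof}

\section{The growth of information}\label{sec-proof}

Proposition~\ref{fewwalls} lets us bound the growth of information on $G$ at one scale by a small fraction of the average growth at a larger scale.

\begin{prop}\label{doubling}
For all large $N$ and all $h\geq Ns^4$,
\[
\PP\{x\in G:I_x(D_N)\leq h/2\text{ and }I_x(D_{2N})\geq h\}\leq16/m.
\]
\end{prop}

\begin{proof}
By (W3) there is a nondecreasing function $\Phi:\R\to[0,h]$ such that $\int J_x(D)\,d\PP(x)=\Phi(\log|D|)$ for every window $D$.

Fix $j\in[N,2N)$. Order $\VV$ at random, choose $p$ uniformly from $\{m^5+1,\dots,2m^5\}$, and let $Y$ consist of the first $p$ elements. If $|\WW(x)|\leq4m^2$, then $Y$ meets $\WW(x)$ with probability at most $8m^7/s\leq1/2$. When it does not, (W1) and \eqref{cheap} give
\[
J_x(D_{j+1})-J_x(D_j)\leq s\Delta+J_x(u_YD_{j+1})-J_x(u_YD_j).
\]
The last difference is nonnegative for all $x$ and $Y$. So Proposition~\ref{fewwalls} gives
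\begin{align*}
\int_G\big(J_x(D_{j+1})&-J_x(D_j)\big)\,d\PP(x)\\
&\leq s\Delta+hN^{-2}+2\,\EE_Y\big(\Phi(\log|u_YD_{j+1}|)-\Phi(\log|u_YD_j|)\big).
\end{align*}

We have $0\leq\log|D_j|\leq\log|D_{j+1}|\leq16\ell2^j\leq m^4\tau_j$. So by \eqref{usize}, the intervals $[\log|u_YD_j|,\log|u_YD_{j+1}|]$ have length at most $m^4\tau_j$ and lie in $[m^5\tau_j,8m^5\tau_j]$. For a fixed ordering, increasing $p$ by $1$ moves the interval to the right by at least $\tau_j$. Thus the intervals with $p$ in one residue class modulo $m^4$ do not overlap, and the expectation above is at most
\[
m^{-1}\big(\Phi(m^5\tau_{j+3})-\Phi(m^5\tau_j)\big).
\]
Summing over $j$ gives
\[
\int_G\big(J_x(D_{2N})-J_x(D_N)\big)\,d\PP(x)\leq Ns\Delta+\frac hN+\frac{6h}m\leq\frac{8h}m.
\]
The integrand is nonnegative, and is at least $h/2$ on the set in question.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The image of a nonatomic invariant measure under multiplication by a nonzero integer is nonatomic and invariant. So it suffices to show that $\int e\,d\mu\neq0$ implies that $\mu$ has an atom.

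Write $m_N$ and $s_N$ for the parameters \eqref{params}, and let $N$ run through the powers of $2$. Since $m_N\geq(\log N)^4$, we can choose $N_0$ such that Proposition~\ref{doubling} applies for $N\geq N_0$ and $\sum_{N\geq N_0}16/m_N<\PP(G)/3$. Choose $c\geq1$ so large that $h_N:=cNs_N^4$ satisfies $\PP\{x:I_x(D_{N_0})>h_{N_0}/2\}<\PP(G)/3$. Since $h_{2N}\geq2h_N$, induction gives a set of positive measure on which $I_x(D_N)\leq h_N/2$ for all $N\geq N_0$.

Take $x$ in this set and put $\theta=x(1)$. Given a large $L$, the least $N$ with $2^N\geq L$ satisfies $N\leq2\log_2L$ and $(1,e^L)\leq D_N$. Hence there is a constant $C$ such that
\begin{equation}\label{heavy}
\mu\big(B(\theta,e^{-L})\big)\geq\exp\big(-(\log\log L)^C\log L\big)\quad\text{for all large $L$.}
\end{equation}

We finish with the counting argument of \cite{EF}. Let $r=\lceil(\log\log L)^{C+1}\rceil$. By \eqref{small}, $\log a_r\leq L^{1/4}$ for large $L$. The products $\prod_{v\leq r}a_v^{\xi_v}$ with $0\leq\xi_v\leq L^{1/2}$ then give at least $L^{r/2}$ elements $t\leq e^{L/10}$ of $\Sigma$. By invariance, each arc $B(t\theta,te^{-L})$ has measure at least $\mu(B(\theta,e^{-L}))$, so by \eqref{heavy} two of these arcs meet. Thus $\|(t-t')\theta\|\leq2e^{-9L/10}$ for some $t\neq t'$, and $\theta$ is within $2e^{-9L/10}$ of a rational $\theta_L$ with denominator at most $e^{L/10}$. For large $L$ we have
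\[
\|\theta_L-\theta_{L+1}\|\leq4e^{-9L/10}<e^{-(2L+1)/10},
\]
which forces $\theta_L=\theta_{L+1}$. So $\theta$ is rational. The rationals therefore have positive $\mu$-measure, and $\mu$ has an atom.
\end{proof}

\section{Traces and KMS states with inverse temperature $0$}\label{sec-traces}

Following \cite{aHLR}, we give $\Gamma\ltimes\RR$ the product $(a,\xi)(b,\eta)=(ab,b\xi+\eta)$. The algebra $\TT(\Sigma\ltimes\N)$ is generated by the left-regular representation $T$ of the submonoid $\Sigma\ltimes\N$, and hence by the isometries $S=T_{(1,1)}$ and $V_a=T_{(a,0)}$. Its dynamics $\sigma$ satisfies $\sigma_t(S)=S$ and $\sigma_t(V_a)=a^{it}V_a$, and a KMS$_0$ state is a $\sigma$-invariant tracial state. The boundary quotient $\partial\TT(\Sigma\ltimes\N)$ is obtained by requiring that $S$ and the $V_a$ be unitary.

\begin{theorem}\label{traces}
Suppose that $\Sigma$ is generated by pairwise coprime integers satisfying \eqref{growth}.
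\begin{enumerate}
\item The extremal KMS$_0$ states of $(\TT(\Sigma\ltimes\N),\sigma)$ are parametrised by the measures $\mu$ in Corollary~\ref{extreme}, and satisfy
\[
\psi_\mu(V_aS^mS^{*n}V_b^*)=\delta_{a,b}\int_\T e((m-n)\theta)\,d\mu(\theta)
\]
for $a,b\in\Sigma$ and $m,n\in\N$.
\item Every extremal tracial state of $\TT(\Sigma\ltimes\N)$ is either the normalised trace of a finite-dimensional irreducible representation, or the pullback of the canonical trace on $C^*(\Gamma\ltimes\RR)$.
\end{enumerate}
\end{theorem}

We need the analogue of \cite[Proposition~3.6]{aHLR}.

\begin{lemma}\label{bdry}
The quotient $\partial\TT(\Sigma\ltimes\N)$ is canonically isomorphic to $C^*(\Gamma\ltimes\RR)=\Gamma\ltimes C(X)$, and every trace on $\TT(\Sigma\ltimes\N)$ factors through it.
\end{lemma}

\begin{proof}
Every finite subset of $\Gamma\ltimes\RR$ has a right translate in $\Sigma\ltimes\N$. So the norm of a $*$-polynomial in the $T_p$ dominates the norm of the same polynomial in the regular representation of the group. The group is amenable, so we get a homomorphism of $\partial\TT(\Sigma\ltimes\N)$ onto $C^*(\Gamma\ltimes\RR)$. Conversely, every group element has the form $pq^{-1}$ with $p,q\in\Sigma\ltimes\N$, so unitary representations of the monoid extend to the group \cite[Theorem~1.2]{L}. This gives an inverse. A trace $\phi$ vanishes on the projections $1-SS^*$ and $1-V_aV_a^*$, so they lie in the ideal $\{b:\phi(b^*b)=0\}$.
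\end{proof}

\begin{proof}[Proof of Theorem~\ref{traces}]
By Lemma~\ref{bdry} we may work in $\Gamma\ltimes C(X)$, where $S$ is the function $x\mapsto e(x(1))$. Write $V_g$ for the unitary corresponding to $g\in\Gamma$. A trace is $\sigma$-invariant if and only if it vanishes on $V_gC(X)$ for all $g\neq1$. Such traces correspond affinely to the $\Gamma$-invariant probability measures on $X$, and hence to the invariant measures on $\T$. So (1) follows from Corollary~\ref{extreme}.

Let $\phi$ be an extremal tracial state, and let $\PP$ be the measure which represents $\phi|_{C(X)}$. An invariant Borel set gives a central projection in the factor generated by $\phi$, so $\PP$ is ergodic. By Corollary~\ref{extreme}, either $\PP$ is carried by a finite orbit $O$ or it is Haar measure. In the first case $\phi$ factors through $\Gamma\ltimes C(O)\cong M_{|O|}(C^*(\Gamma_O))$, where $\Gamma_O$ is the common stabiliser. Since $\Gamma_O$ is abelian, $\phi$ is the normalised trace of an irreducible representation of dimension $|O|$.

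In the second case, fix $g\neq1$. The functional $f\mapsto\phi(V_gf)$ is a measure on $X$, and is absolutely continuous with respect to $\PP$ by the Cauchy--Schwarz inequality. The trace property shows that it vanishes on each open set which is disjoint from its translate by $g$. So it is carried by the fixed points of $g$. These lie in the Haar-null set $\{x:x(g-1)=0\}$, and hence the measure is zero. Thus $\phi$ is the canonical trace.
\end{proof}

\appendix
\section{Concluding remarks}\label{app}

\subsection{Other semigroups and higher dimensions}
A measure which is invariant under $b$ and $ab$ is invariant under $a$. So Theorem~\ref{main} holds for every subsemigroup of $\nx$ whose group of fractions contains pairwise coprime integers satisfying \eqref{growth}.

We can also classify the ergodic measures $\nu$ for the scalar action of $\Sigma$ on $\T^d$. The image of $\nu$ under a character is ergodic, and so is Lebesgue measure or is finitely supported. The characters of the second kind form a subgroup $\Lambda$ of $\Z^d$, and $\widehat\nu$ vanishes off $\Lambda$. Hence $\nu$ is invariant under translation by $\Lambda^\perp$, and its image in $\T^d/\Lambda^\perp$ is the uniform measure on a finite orbit.

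\subsection{Finitely many generators}
Kadyrov has shown that the nonatomic measures invariant under five given multiplicatively independent integers form a weak*-closed set \cite[Corollary~1.3]{K}. This turns Theorem~\ref{main} into a uniform statement about finitely generated semigroups.

\begin{cor}
For every $\eta>0$ there exists $r$ such that every nonatomic probability measure $\mu$ which is invariant under $a_1,\dots,a_r$ satisfies $\sup_{n\neq0}|\widehat\mu(n)|\leq\eta$.
\end{cor}

\begin{proof}
Otherwise, after multiplying by suitable integers, we get nonatomic measures $\mu_r$ which are invariant under $a_1,\dots,a_r$ and have $|\widehat\mu_r(1)|>\eta$. A limit point is $\Sigma$-invariant, is nonatomic by Kadyrov's result, and is not Lebesgue measure.
\end{proof}

Our argument does not give exact rigidity for finitely many generators. The exceptional set in Proposition~\ref{fewwalls} has to be summed over $N$ scales, and our bound for it is exponentially small only in the number of available directions. So at scales near $N$ we need more than $\log N$ generators, and this is the source of the triple logarithm in \eqref{growth}.

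\subsection{Relations with earlier work}
Einsiedler and Fish use the counting argument at the end of \S\ref{sec-proof}, which is in the spirit of Bourgain and Lindenstrauss \cite{BL}, to produce positive entropy. They then apply the theorem of Rudolph and Johnson. Their result needs no coprimality, and so is not contained in ours. For thin semigroups the same counting gives far less than positive entropy, and our contribution is the opposing estimate \eqref{heavy}.

The search for cubes was motivated by the product structure of conditional measures along different Lyapunov directions, which Einsiedler and Katok exploit in positive entropy \cite{EK}. The description of small residues by disjoint polytopes in the space of exponents is used by Kadyrov \cite[\S3]{K}, who proves nonconcentration in every fixed rank at least five by methods related to the subspace theorem. In Proposition~\ref{nonconc} the rank grows, and the classical packing bound from the difference body of a simplex \cite{RS} is enough.

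\end{document}
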